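# Right Inverses for K-theory and the Splitting Problem for Kirchberg Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a class of countable graded abelian groups closed under finite direct sums. We show that K-theory has a right inverse from $\mathcal C$, with injective homomorphisms, to the UCT Kirchberg algebras if and only if $\mathcal C$ consists of rational vector spaces. The same condition decides whether $\operatorname{Aut}(A)\to\operatorname{Aut}K_*(A)$ splits for all stable $A$ with K-theory in $\mathcal C$. When $K_*(A)$ is finitely generated, this map always splits over a subgroup of finite index. On the other hand, four commuting automorphisms of $K_*(A)$ need not come from commuting automorphisms of $A$. The proofs rest on three results about group actions on modules over the K-theory spectrum.

## Introduction

A *Kirchberg algebra* will mean a separable, nuclear, simple, purely infinite C\*-algebra satisfying the universal coefficient theorem (UCT). By the Kirchberg–Phillips theorem [14, 16], such an algebra is determined by its K-theory, and every homomorphism of K-groups comes from a $*$-homomorphism. The theorem does not say that these $*$-homomorphisms can be chosen compatibly with composition. Benson, Kumjian and Phillips [2] observed that they cannot if all homomorphisms are allowed. Spielberg [18] raised the question for injective homomorphisms.

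Restricting that question to the automorphisms of one object gives Katsura's *splitting problem* [8]: does the surjection $\operatorname{Aut}(A)\to\operatorname{Aut}K_*(A)$ split? Here automorphisms of $K_*(A)$ must fix $[1]$ if $A$ is unital. Restricting it to one group acting on $K_*(A)$ gives the *lifting problem*.

Lifts were constructed for involutions in [2], for prime order in [18], and for finite groups with cyclic Sylow subgroups in [8], where splittings for some special algebras were deduced. Finite groups acting on suitably UHF-absorbing algebras are treated in [1]. For torsion-free amenable groups, [7] and [13] relate actions to bundles over the classifying space. The lifting problem for amenable groups is recorded as open in [5].

We answer the question about right inverses for every class of K-groups closed under finite direct sums. A right inverse exists exactly when the groups are rational, and otherwise even the splitting problem has a negative answer (Theorem 2.2). In particular, every action of every group on the K-theory of a Kirchberg algebra absorbing the universal UHF algebra lifts.

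For finitely generated K-theory we prove that the splitting problem has a positive answer up to finite index (Theorem 2.4). So every action of every group on such K-theory lifts on a subgroup of finite index. Finally, we show that the lifting problem has a negative answer for $\mathbf Z^4$, and for every virtually polycyclic group of Hirsch length at least four (Theorem 2.6).

The underlying homotopy problem is a K-theoretic form of Steenrod's problem on equivariant Moore spaces. The use of Steenrod operations against that problem is due to Carlsson [4], and Smith [17] studied it for free abelian groups. Our example for $\mathbf Z^4$ is obtained differently, from $K_3(\mathbf Z)$ and the fundamental theorem of algebraic K-theory. To pass to Kirchberg algebras we use Kumjian's construction [9], following [2] and [13].

The first section contains the results on modules. The second constructs the algebras and proves the theorems just described.

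## 1. Realizations of modules by K-theory spectra

Throughout, $\mathbf S$ is the sphere spectrum, and $KU$ and $ku$ are the periodic and connective complex K-theory spectra. Graded means $\mathbf Z/2$-graded. Rings are identified with their Eilenberg–Mac Lane spectra, and module categories are derived, as in [11]. A *lattice* is a module whose underlying group is free of finite rank.

For $KU$-modules there is a universal coefficient sequence
$$0\to \operatorname{Ext}(\pi_*X,\pi_{*+1}X')\to[X,X']\to\operatorname{Hom}(\pi_*X,\pi_*X')\to0 .$$
The left term records the extension of homotopy groups defined by the cofibre of a map. Two maps in that term compose to zero.

**Definition 1.1.** For a group $\Gamma$, let $\mathcal M(\Gamma)$ be the $\infty$-category of functors from $B\Gamma$ to $KU$-modules. A graded $\Gamma$-module is *realizable* if it is isomorphic to $\pi_*Y$ for some $Y\in\mathcal M(\Gamma)$. The constant functor with value $KU$ is again denoted $KU$.

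The following three theorems are the goal of this section.

**Theorem 1.2.** *For each prime $p$ there is an integer $n=n(p)$ with the following property. Let $M$ and $M'$ be graded abelian groups such that multiplication by $p$ on $M$ is not bijective. Then the $SL_n(\mathbf Z)$-module $(\mathbf Z^n\otimes M)\oplus M'$, with trivial action on $M$ and $M'$, is not realizable.*

**Theorem 1.3.** *For each $r\geq1$ there is an integer $q\geq3$ with the following property. Let $v\in\mathbf Z^r$ and*
$$\Gamma=\{g\in GL_r(\mathbf Z): g\equiv1 \bmod q,\ gv=v\}.$$
*There are $Y\in\mathcal M(\Gamma)$, with $\pi_0Y$ the standard module $\mathbf Z^r$ and $\pi_1Y=0$, and a morphism $e:KU\to Y$ with $e(1)=v$.*

**Theorem 1.4.** *Let $\Gamma$ be virtually polycyclic of Hirsch length at least four. There is a lattice $L$, on which $\Gamma$ acts through a finite quotient, such that no $\Gamma$-module concentrated in even degree and having $L$ as a direct summand is realizable.*

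*Proof of Theorem 1.2.* We first choose $n$. Let $G=(\mathbf Z/p)^2$, let $x_1,x_2$ be the standard basis of $H^1(G;\mathbf F_p)$, and let $y_1,y_2$ be their Bocksteins. Let $c\in H^3(G;\mathbf Z)$ be the integral Bockstein of $x_1x_2$. Its reduction is $\bar c=y_1x_2-x_1y_2$, and the Milnor operation $Q_1$ gives
$$Q_1\bar c=y_1y_2^p-y_1^py_2\neq0 .$$
Let $B$ be the $(2p+2)$-skeleton of a model of $BG$ with finite skeleta. Then $Q_1\bar c$ is still nonzero on $B$.

Using a free resolution, write $c$ as the Yoneda product of three exact sequences of $G$-lattices
$$0\to L_i\to L_{i+1}\to L_{i+2}\to0,\qquad i=0,2,4, \tag{1.1}$$
with indices modulo $6$ and $L_0=\mathbf Z$. Choose an odd prime $\ell\ne p$ and a primitive $\ell$th root of unity $\zeta$, and put $W_i=L_i\otimes\mathbf Z[\zeta]$.

The lattice $W_1\oplus\dots\oplus W_5$ defines an element of the group $[B,BGL(\mathbf Z)^+]$. This element has finite order, because $B$ is finite and the map factors through the rationally acyclic space $BG$. Adding further copies of the lattice and a trivial summand, we obtain a $G$-lattice $U$ with $W_1\oplus\dots\oplus W_5$ as a direct summand, such that $G$ acts with determinant one and $B\to BSL(U)^+$ is null. Put $W=W_0\oplus U$ and $n=\operatorname{rank}W$.

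Suppose that $Y\in\mathcal M(SL(W))$ realizes $(W\otimes M)\oplus M'$. We may localize everything at $p$. We will turn the sequences (1.1) into cofibre sequences in $\mathcal M(G)$.

The centralizer of $G$ in $SL(W)$ maps to the units of the ring of homotopy classes of endomorphisms of $Y$ in $\mathcal M(G)$. Let $\omega_i$ be multiplication by $\zeta$ on $W_i$ and the identity on the other summands of $W$. The elements
$$e_i=1-\ell^{-1}(1+\omega_i+\dots+\omega_i^{\ell-1})$$
are commuting idempotents in this ring, and $e_i$ induces the projection onto $W_i\otimes M$. Let $Y_i$ be the corresponding summand of $Y$.

An idempotent inducing zero on homotopy groups is zero. Hence commuting idempotents that agree on homotopy groups are equal. It follows that the $e_i$ are orthogonal, and that for $i\neq j$ the idempotent formed in the same way from $\omega_i\omega_j$ is $e_i+e_j$.

Let $f:W_i\to W_j$ and $g:W_j\to W_k$ come from one of the sequences (1.1). Extend them by zero to $W$, and put $u=1+f$ and $v=1+g$. These elements centralize $G$. They commute with each other, since $gf=fg=0$. Moreover $u$ commutes with $\omega_k$ and $\omega_i\omega_j$, and $v$ commutes with $\omega_i$. Therefore
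$$(e_kve_j)(e_jue_i)=e_kv(e_i+e_j)ue_i=e_kvue_i=e_kuve_i=ue_ke_iv=0 .$$
Thus we have maps $Y_i\to Y_j\to Y_k$, inducing $f\otimes1$ and $g\otimes1$, with null composite. A resulting map from the cofibre of the first to $Y_k$ is an isomorphism on homotopy groups. We obtain a cofibre sequence
$$Y_i\to Y_j\to Y_k\xrightarrow{\ \delta\ }\Sigma Y_i .$$
Composing the three connecting maps gives $\Delta:Y_0\to\Sigma^3Y_0$.

Next we show that $Y_0$ is constant over $B$. Let $X$ be its underlying $KU$-module. Since $\omega_0$ commutes with $SL(U)$, the object $Y_0$ is restricted from an object of $\mathcal M(SL(U))$ with trivial action on homotopy groups. That object is classified by a map $BSL(U)\to B\operatorname{Aut}(X)$. On fundamental groups this map lands in the kernel of $\pi_0\operatorname{Aut}(X)\to\operatorname{Aut}(\pi_*X)$, which is abelian. As $SL(U)$ is perfect, the map factors through $BSL(U)^+$, and so is null on $B$. Consequently $\Delta$ gives a class in $E^3(B)$, where $E=\operatorname{End}_{KU}(X)$.

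We locate this class in the Atiyah–Hirzebruch spectral sequence. The sequences (1.1) split as sequences of abelian groups. By the universal coefficient sequence, each $\delta$ is therefore null over a point, and has skeletal filtration at least one. Its leading term in $H^1(B;[Y_k,Y_i])$ is the cocycle that measures how monodromy moves a splitting of $Y_j$ over the base point. On homotopy groups this is, up to sign, the extension class of the corresponding sequence of modules.

Composition adds filtrations and multiplies leading terms. Hence $\Delta$ is represented by a permanent cycle in $H^3(B;\pi_0E)$ whose image in $H^3(B;\operatorname{End}(\pi_*X))$ is $\pm c\otimes\mathrm{id}$.

Since $p$ is not invertible on $\pi_*X=\mathbf Z[\zeta]\otimes M$, there is an additive map $\operatorname{End}(\pi_*X)\to\mathbf F_p$ taking the identity to $1$. Its composite with $\pi_0E\to\operatorname{End}(\pi_*X)$ is induced by a $KU$-module map $E\to KU/p$. So $\bar c$ is a permanent cycle in the spectral sequence for $(KU/p)^*(B)$. But $KU/p$ is a sum of shifts of the Morava K-theory $K(1)$, so the first nonzero differential is a unit times $Q_1$. This contradicts $Q_1\bar c\neq0$. ∎

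For Theorem 1.3 we use the ring spectra $A_q=\mathbf S\times_{\mathbf Z/q}\mathbf Z$.

**Lemma 1.5.** *For each $d$ there is $q\geq3$ such that the projection $A_q\to\mathbf Z$ lifts to a map of $E_1$-rings $A_q\to\tau_{\le d}\mathbf S$.*

*Proof.* If $q$ divides $q'$, there is a map $A_{q'}\to A_q$ over $\mathbf Z$. Suppose we have a lift $A_q\to\tau_{\le j-1}\mathbf S$, where $j\geq1$. The ring $\tau_{\le j}\mathbf S$ is a square-zero extension of $\tau_{\le j-1}\mathbf S$ by $\Sigma^jF$, where $F=\pi_j\mathbf S$ is finite. The obstruction to a further lift lies in the topological Hochschild cohomology group $THH^{j+2}(A_q;F)$ [11, §§7.3.5, 7.4.1].

The normalized bar construction gives a spectral sequence for this group with terms $H^*(\bar A_q^{\otimes k};F)$, where $\bar A_q$ is the cofibre of the unit. The projection to $\mathbf S$ identifies $\bar A_q$ with $q\mathbf Z$. Only the terms with $1\le k\le j+2$ contribute in total degree $j+2$.

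For $q'=q|F|$, the map $\bar A_{q'}\to\bar A_q$ is multiplication by $|F|$ on the spectrum $\mathbf Z$. It induces zero on all these terms. Restriction to $A_{q'}$ therefore raises filtration, and $j+2$ such restrictions kill the obstruction. The lemma follows by induction on $j$. ∎

*Proof of Theorem 1.3.* Put $d=r(r+1)/2$ and choose $q$ by Lemma 1.5. The group $\Gamma$ is torsion-free and acts properly on $GL_r(\mathbf R)/O(r)$, so $B\Gamma$ has a model of dimension $d$.

Since $\Gamma$ acts trivially modulo $q$, it acts on the free $A_q$-module
$$\mathbf S^r\times_{(\mathbf Z/q)^r}\mathbf Z^r$$
through the last factor. The pair $(v,v)$ gives a homotopy fixed point. Extending scalars, we obtain a local system of free $\tau_{\le d}\mathbf S$-modules on $B\Gamma$ lifting $\mathbf Z^r$, together with a section lifting $v$.

The fibre of $BGL_r(\mathbf S)\to BGL_r(\tau_{\le d}\mathbf S)$ is $(d+1)$-connected, so the local system lifts to $\mathbf S$. The spectrum $\tau_{>d}\mathbf S^r$ is $d$-connected, so the section lifts as well. Now tensor with $KU$. ∎

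We turn to Theorem 1.4. We will use Milnor patching [12, §16.2]. Given a pullback square of connective $E_\infty$-rings in which one of the maps to the corner is surjective on $\pi_0$, bounded below modules over the pullback are equivalent to pairs of bounded below modules identified over the corner. Perfect modules correspond to pairs of perfect modules.

Let $k=\tau_{\le2}ku$. This is a square-zero extension of $\mathbf Z$, so it is the pullback of two ring maps $d,d_0:\mathbf Z\to\mathbf Z\oplus\Sigma^3\mathbf Z$, where $d_0$ is the standard inclusion. For a $\mathbf Z$-module $X$, regard the extension of scalars $d^*X$ as a $\mathbf Z$-module through $d_0$. There is a natural cofibre sequence
$$\Sigma^3X\to d^*X\to X\xrightarrow{\ o(X)\ }\Sigma^4X .$$
The natural transformation $o$ applies also to complexes of $\Gamma$-modules, viewed as local systems on $B\Gamma$. It commutes with shifts and with restriction along group homomorphisms. By naturality, if $o(X)=0$ then $o$ vanishes on every direct summand of $X$.

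**Lemma 1.6.** *A bounded below complex $X$ of $\Gamma$-modules lifts to a local system of bounded below $k$-modules if and only if $o(X)=0$. If a $\Gamma$-module $M$, placed in even degree, is realizable, then $o(M)=0$.*

*Proof.* The map $o(X)$ vanishes exactly when $d^*X\to X$ has a $\mathbf Z$-linear section. Such a section amounts to a map $d_0^*X\to d^*X$ over $X$, which is necessarily an equivalence. By patching, these equivalences give the lifts to $k$.

If $Y$ realizes $M$, then $\mathbf Z\otimes_{ku}\tau_{\ge0}Y$ is the cofibre of the Bott map on $\tau_{\geq 0}Y$, which is $M$. So $k\otimes_{ku}\tau_{\ge0}Y$ is a lift of $M$. ∎

In the next two lemmas, $K$ denotes algebraic K-theory. Let $\mathcal P$ be the category of perfect complexes over a commutative noetherian ring $A$ supported on an ideal $J$. Define $\mathcal P[s]$ in the same way from $A[s]$ and $J$, and $\operatorname{Nil}\mathcal P$ from $A[\nu]$ and $(J,\nu)$.

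The forgetful functor $U:\operatorname{Nil}\mathcal P\to\mathcal P$ has the natural automorphism $1-\nu$. This loop of functors defines a homomorphism
$$\sigma:K_j(\operatorname{Nil}\mathcal P)\to K_{j+1}(\mathcal P).$$
The following is a form of the fundamental theorem of algebraic K-theory. We write $\mathrm{ev}_a$ for the substitution $s=a$.

**Lemma 1.7.** *There is a homomorphism $\partial:K_{j+1}(\mathcal P[s])\to K_j(\operatorname{Nil}\mathcal P)$, natural under base change, with $\sigma\partial=\pm(\mathrm{ev}_1-\mathrm{ev}_0)$.*

*Proof.* We use excision, localization and the projective bundle theorem with supports [19, §7]. On $\mathbf P^1_A$ put $s=z_1/z_0$ and $\nu=z_0/z_1$. Then $\operatorname{Nil}\mathcal P$ consists of the complexes supported at infinity over $J$. Let $\partial$ be the boundary map of the localization sequence.

The automorphism $1-s\nu$ of the functor $P\mapsto (UP)[s]$ defines a map $\sigma':K_j(\operatorname{Nil}\mathcal P)\to K_{j+1}(\mathcal P[s])$, with $\mathrm{ev}_1\sigma'=\sigma$ and $\mathrm{ev}_0\sigma'=0$. This automorphism is the ratio of the two natural maps
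$$z_0-z_1\nu,\ \ z_0:\ UP\otimes\mathcal O(-1)\to UP\otimes\mathcal O,$$
where $\nu$ now denotes the given endomorphism of $UP$. Their cofibres are $P$ and $\iota UP$, where $\iota$ equips a complex with the zero endomorphism. The formula for the boundary of a $K_1$-class, applied in the category of exact functors, gives $\partial\sigma'=\pm(1-\iota U)$.

Also $U\partial=0$, because $U$ extends to the global sections functor on $\mathbf P^1_A$. Hence $y\mp\sigma'\partial y$ lies in the kernel of $\partial$ for every $y$. It therefore comes from $\mathbf P^1_A$, so it is extended from $\mathcal P$, and is killed by $\mathrm{ev}_1-\mathrm{ev}_0$. ∎

Let $R=\mathbf Z[\mathbf Z^4]$, with group generators $t_1,\dots,t_4$. Call a complex of $R$-modules *small* if its total homology is a finite $2$-group on which the $t_i$ act unipotently.

**Lemma 1.8.** *There is a small complex $X$ with $o(X)\neq0$.*

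*Proof.* Let $D=\mathbf Z[\varepsilon]/(\varepsilon^2)$, and let $\mathcal P$ consist of the perfect $D$-complexes supported at $2$. By a theorem of Bökstedt [15], the trace map
$$K_3(\mathbf Z)=\mathbf Z/48\longrightarrow THH_3(\mathbf Z)=\mathbf Z/2$$
is onto. Choose $\lambda\in K_3(\mathbf Z)$ of order $16$. Its trace is nonzero.

The unit $1+\varepsilon s_1s_2s_3s_4$ of $D[s_1,\dots,s_4]$ becomes a sixteenth power when $2$ is inverted. Its product with $\lambda$ therefore lifts to a class in $K_4(\mathcal P[s_1,\dots,s_4])$. Apply Lemma 1.7 to each of the four variables. We obtain an object $Y$ of $\operatorname{Nil}^4\mathcal P$ such that $\sigma^4[Y]\in K_4(\mathcal P)$ maps to
$$\pm\lambda\cdot[1+\varepsilon]\in K_4(D).$$

With $t_i=1-\nu_i$, the object $Y$ is a local system on the torus $T^4$ with values in $\mathcal P$. By the definition of $\sigma$, the class $\sigma^4[Y]$ is the restriction of the resulting map $\Sigma^\infty_+T^4\to K(\mathcal P)$ to the top cell, which splits off stably. Put $X=\mathbf Z\otimes_DY$. This complex is small.

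Suppose that $o(X)=0$. By Lemma 1.6, $X$ lifts to $k$. Patching this lift with $Y$, we lift $Y$ to a local system of perfect modules over
$$\widetilde D=k\times_{\mathbf Z}D=k\oplus\mathbf Z\varepsilon$$
which vanish when $2$ is inverted. Thus $\lambda\cdot[1+\varepsilon]$ lifts to a class in $K_4(\widetilde D)$ that dies in $K_4(\widetilde D[1/2])$. The trace of this class dies in $THH_4(\widetilde D[1/2])=THH_4(\widetilde D)[1/2]$, so it is $2$-power torsion.

Grade $D$ and $\widetilde D$ by powers of $\varepsilon$. For a trivial square-zero extension $A\oplus N$, the weight one summand of $THH(A\oplus N)$ is $S^1_+\otimes THH(A;N)$ [10]. In degree four, the weight one summand for $\widetilde D$ is therefore
$$THH_4(k;\mathbf Z)\oplus THH_3(k;\mathbf Z). \tag{1.2}$$

We claim that (1.2) has no $2$-torsion. It suffices to show that $THH_j(k;\mathbf F_2)=0$ for $j=4,5$. The algebra $H_*(ku;\mathbf F_2)$ is polynomial on generators of degrees $2,6,7,15,\dots$. The Tor spectral sequence for
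$$THH(ku;\mathbf F_2)=\mathbf F_2\otimes_{\mathbf F_2\otimes ku}\mathbf F_2$$
is thus exterior on classes of degrees $3,7,8,16,\dots$, and vanishes in degrees $4$ and $5$. The cofibre of $ku\to k$ is $5$-connective. By the bar construction, the cofibre of $THH(ku;\mathbf F_2)\to THH(k;\mathbf F_2)$ is $6$-connective. This proves the claim.

It follows that the trace of $\lambda\cdot[1+\varepsilon]$ has zero component in weight one. However, the weight one part of $THH_*(D)$ is free over $THH_*(\mathbf Z)$ on $\varepsilon$ and $d\varepsilon$. The trace is multiplicative, and takes $[1+\varepsilon]$ to $d\log(1+\varepsilon)=d\varepsilon-\varepsilon\,d\varepsilon$. The component in question is therefore $\operatorname{tr}(\lambda)\,d\varepsilon\neq0$, a contradiction. ∎

**Lemma 1.9.** *There is a lattice $L$, on which $\mathbf Z^4$ acts through a finite $2$-group, with $o(L)\neq0$.*

*Proof.* For $m$ a power of $2$, let $P_m$ be either
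$$R/(m,\,t_1^m-1,\dots,t_4^m-1)\qquad\text{or}\qquad R/(t_1^m-1,\dots,t_4^m-1),$$
with the same choice for all $m$. Let $C_m$ be the cofibre of $R\to P_m$.

Resolve $P_m$ by its Koszul complex. In positive degrees, the transition map $P_{m'}\to P_m$ is given by nonempty products of the elements $m'/m$ and $(t_i^{m'}-1)/(t_i^m-1)$. These elements annihilate any given small module once $m'/m$ is large. For a small complex $X$, the modules $[X,\Sigma^jR]$ and $[R,\Sigma^jX]$ are small. Filtering by Koszul degree, we see that for every $j$ the tower $[X,\Sigma^jC_m]$ is pro-zero, and the direct system $[C_m,\Sigma^jX]$ has zero colimit.

Now let $X$ be small, with no homology in negative degrees, and with $o(X)\ne0$. A map $R^r\to X$ that is onto on $H_0$ extends to $P_m^r$ for large $m$. Since $\operatorname{Ext}_R^j(\mathbf F_2,R)=0$ for $j<5$, we have $[X,\Sigma^4R]=0$. So the tower $[X,\Sigma^4P_m]$ is pro-zero. After increasing $m$, we obtain $g:P_m^r\to X$ which is onto on $H_0$ and induces the zero map
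$$[X,\Sigma^4P_m^r]\to[X,\Sigma^4X].$$

Let $X'$ be the cofibre of $g$. If $o(X')$ were zero, then by naturality $o(X)$ would factor through $\Sigma^4g$, and so would vanish. Hence $o(X')\neq0$.

Begin with the complex of Lemma 1.8 and use the first choice of $P_m$. If the homology of $X$ lies in degrees $0,\dots,h$ with $h\geq1$, then $X'$ is small with homology in degrees $1,\dots,h$. Shifting and repeating, we arrive at a small module $X$. One more step, with the second choice of $P_m$, gives $X'=\Sigma L$. Here $L$ is the kernel of a surjection $\mathbf Z[(\mathbf Z/m)^4]^r\to X$, so it is a lattice of the required kind. ∎

*Proof of Theorem 1.4.* Let $L$ be as in Lemma 1.9. The class $o(L)$ is a nonzero element of $H^4(\mathbf Z^4;\operatorname{End}L)$, which is the group of coinvariants of $\operatorname{End}L$. It is inflated from a finite $2$-group, so it has $2$-power order. Choose an invariant homomorphism $f:\operatorname{End}L\to\mathbf Q_2/\mathbf Z_2$ that is nonzero on it, with value $\alpha$.

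Inflation gives an isomorphism
$$\varinjlim_j H^4((\mathbf Z/2^j)^4;\mathbf Q_2/\mathbf Z_2)\cong H^4(\mathbf Z^4;\mathbf Q_2/\mathbf Z_2).$$
So for some $j$ we have $f_*o(L)=\alpha\,a_1a_2a_3a_4$ on $(\mathbf Z/2^j)^4$, where the $a_i$ are the coordinate classes. Fix this $j$.

We claim that a poly-$\mathbf Z$ group of Hirsch length $h\geq i$ has a subgroup $H$ of finite index, homomorphisms $b_1,\dots,b_i:H\to\mathbf Z/2^j$, and a class $z\in H_i(H;\mathbf Z)$, such that $\langle b_1\cdots b_i,z\rangle$ is odd.

We use induction on $h$, the case $i=0$ being trivial. Write the group as $N\rtimes\langle t\rangle$. Apply the inductive hypothesis to $N$, with $\min(i,h-1)$ homomorphisms, obtaining a subgroup $N_0$ and a class $z$. Some power $t^m$ normalizes $N_0$ and fixes these homomorphisms, which then extend to $H=N_0\rtimes\langle t^m\rangle$. This suffices if $i<h$.

If $i=h$, then $z$ lies in $H_{h-1}(N_0;\mathbf Z)\cong\mathbf Z$, so we may also arrange that $t^m$ fixes $z$. Let $b_h$ come from the projection $H\to\langle t^m\rangle\cong\mathbf Z$. The Wang sequence supplies a class in $H_h(H;\mathbf Z)$ whose cap product with $b_h$ is the image of $z$. This proves the claim.

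Thus $\Gamma$ has a subgroup $H$ of finite index with a homomorphism $b:H\to(\mathbf Z/2^j)^4$ and a class $z$ such that $\langle f_*o(b^*L),z\rangle$ is an odd multiple of $\alpha$. In particular $o(b^*L)\neq0$. The lattice induced from $b^*L$ to $\Gamma$ contains $b^*L$ as a direct summand on restriction to $H$. So it too has nonzero obstruction, and Lemma 1.6 completes the proof. ∎

## 2. Kirchberg algebras with prescribed symmetries

From now on $K$ denotes operator K-theory. It refines to a functor from C\*-algebras to $KU$-modules that is homotopy invariant, stable, exact, and compatible with direct sums [3]. Hence *if $\Gamma$ acts on any C\*-algebra $A$, then the $\Gamma$-module $K_*(A)$ is realizable.*

We will use the following theorem of Kumjian [9, Theorem 3.1]. Let $B$ be a unital separable nuclear C\*-algebra satisfying the UCT, faithfully represented on a separable Hilbert space $H$ with no nonzero compact operators in its image. Then the Toeplitz algebra of the correspondence $H\otimes B$ is a unital Kirchberg algebra, and the inclusion of $B$ is a KK-equivalence.

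**Theorem 2.1.** *Let $1\le n\le\infty$, and put $R_n=\mathbf Z[1/n!]$, with $R_\infty=\mathbf Q$. Let $\mathcal V_n$ be the category of countable graded torsion-free $R_n$-modules $V=V_0\oplus V_1$, with each $V_i$ of rank at most $n$, and injective graded homomorphisms.*

1. *There is a functor $\Phi$ from $\mathcal V_n$ to stable Kirchberg algebras with a natural isomorphism $K_*\Phi(V)\cong V$.*
2. *There is likewise a functor from pairs $(V,e)$, with $e\in V_0$ and morphisms preserving $e$, to unital Kirchberg algebras and unital $*$-homomorphisms, under which $[1]$ corresponds to $e$.*

*Proof.* Regard $V$ as a discrete group. Let $T(V)$ be Kumjian's algebra for $C^*(V)$ acting on $\ell^2(V)\otimes\ell^2(\mathbf N)$. An injective homomorphism of groups induces a morphism of these correspondences. By the universal property of Toeplitz algebras, $T$ is a functor. Since $V$ is an increasing union of lattices, there is a natural isomorphism $K_*T(V)\cong\bigwedge V$.

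Fix a stable Kirchberg algebra $F$ with $K_0(F)=K_1(F)=R_n$, and put $S(V)=T(V)\otimes F$. Then
$$K_*S(V)=\bigoplus_{a,b\geq0}\textstyle\bigwedge^aV_0\otimes\bigwedge^bV_1\otimes K_*(F).$$
The summands $V_0\otimes K_1(F)$ and $V_1\otimes K_0(F)$ form a copy of the graded group $V$. We will remove the other summands by natural endomorphisms.

For positive integers $k,l$, let $\psi_{kl}$ be multiplication by $k$ on $V_0$ and by $l$ on $V_1$. This is a natural injective endomorphism, and $T(\psi_{kl})$ acts on $\bigwedge^aV_0\otimes\bigwedge^bV_1$ as $k^al^b$.

Let $m\le n$ be a positive integer. The Vandermonde determinant of $1,\dots,m+1$ is a unit in $R_n$. So there are $r_{kl},s_{kl}\in R_n$, for $1\le k,l\le m+1$, such that
$$\sum_{k,l} r_{kl}k^al^b=\delta_{(a,b),(0,1)},\qquad \sum_{k,l} s_{kl}k^al^b=\delta_{(a,b),(1,0)}\qquad(0\le a,b\le m).$$
Choose nonzero endomorphisms $\gamma_{kl}$ of $F$ inducing $r_{kl}$ on $K_0$ and $s_{kl}$ on $K_1$. Choose isometries $w_{kl}$ with orthogonal ranges in the multiplier algebra of $F$. None of these choices depends on $V$, so
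$$\varphi_m=\sum_{k,l}\operatorname{Ad}(1\otimes w_{kl})\circ\bigl(T(\psi_{kl})\otimes\gamma_{kl}\bigr)$$
is a natural injective endomorphism of $S(V)$. On K-theory it acts by a scalar on each summand. The scalar is $1$ on the two summands forming $V$, and $0$ on the other summands with $a,b\le m$.

Let $\Phi(V)$ be the stabilization of the inductive limit of copies of $S(V)$ whose $m$th connecting map is $\varphi_{\min(m,n)}$. This is a stable Kirchberg algebra, functorial in $V$. By continuity its K-theory is naturally $V$. This proves (1).

For (2), note that the category of pairs is the disjoint union of the subcategories where $e=0$ and where $e\neq0$. These have initial objects $(0,0)$ and $(R_n,1)$. In the algebra assigned by $\Phi$ to each initial object, fix a nonzero projection of the distinguished class. Its images give a natural projection of class $e$ in $\Phi(V)$. Take the corresponding corner. ∎

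**Theorem 2.2.** *Let $\mathcal C$ be a class of countable graded abelian groups closed under finite direct sums. The following are equivalent:*

1. *There is a functor $\Phi$ from $\mathcal C$, with injective homomorphisms, to stable Kirchberg algebras, with a natural isomorphism $K_*\Phi\cong\mathrm{id}$.*
2. *The map $\operatorname{Aut}(A)\to\operatorname{Aut}K_*(A)$ splits for every stable Kirchberg algebra $A$ with $K_*(A)\in\mathcal C$.*
3. *Every group in $\mathcal C$ is a rational vector space.*

*More precisely, let $A$ be a Kirchberg algebra, unital or not. If $K_*(A)$ is rational, the map splits. If $K_*(A)=M^{n(p)}\oplus M'$, where $p$ is not invertible on $M$, and where $[1]\in M'$ in the unital case, it does not split.*

*Proof.* Theorem 2.1 with $n=\infty$ shows that (3) implies (1). A functor gives a splitting on each automorphism group. By the Kirchberg–Phillips theorem, (1) therefore implies (2), and the map splits whenever $K_*(A)$ is rational.

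The last assertion follows from Theorem 1.2, since a splitting would make the $SL_{n(p)}(\mathbf Z)$-module $M^{n(p)}\oplus M'$ realizable. If $M\in\mathcal C$ is not rational, then some prime $p$ is not invertible on $M$, and $M^{n(p)}\in\mathcal C$. So (2) implies (3). ∎

To apply Theorem 1.3, we must convert an object of $\mathcal M(\Gamma)$ into an action. Related realization results appear in [7] and [13]. We give a construction that needs no amenability and controls the unit.

**Proposition 2.3.** *Let $\Gamma$ be a countable group of finite cohomological dimension. Let $Y\in\mathcal M(\Gamma)$ have countable homotopy groups, and let $e:KU\to Y$ be a morphism. Then $\Gamma$ acts on a unital Kirchberg algebra $A$ with an equivariant isomorphism $K_*(A)\cong\pi_*Y$ taking $[1]$ to $e(1)$.*

*Proof.* Call an object of $\mathcal M(\Gamma)$ *free* if it is a countable sum of shifts of $KU\otimes\Gamma_+$. Put $Y^0=KU$. Given $Y^j\to Y$ with fibre $F_j$, choose a free object $P_j$ and a map $P_j\to F_j$ that is onto on homotopy groups. Let $Y^{j+1}$ be the cofibre of $P_j\to Y^j$.

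Up to shift, $\pi_*F_{j+1}$ is the kernel of $\pi_*P_j\to\pi_*F_j$. As $\mathbf Z\Gamma$ has finite global dimension, this kernel is eventually projective. Adding a free summand of infinite rank in each parity to $P_j$ makes it free. We may then take $P_{j+1}=F_{j+1}$, and the process ends at $Y$.

We construct separable type I $\Gamma$-algebras $B_j$ with $K(B_j)\simeq Y^j$, and classes in $KK^\Gamma(\mathbf C,B_j)$ lifting the image of $1$ in $\pi_0Y^j$. Start with $B_0=\mathbf C$.

Each generator of $P_j$, indexed by $i\in I$, gives a class in $K_*(B_j)$. Represent it by a $*$-homomorphism $\phi_i:C_i\to B_j\otimes\mathcal K$. Here $C_i$ is $C_0(\mathbf R)$ for an odd class, and Cuntz's type I algebra $q\mathbf C$ for an even class [6]. Placing the translates $g\circ\phi_i$ along the diagonal gives an equivariant $*$-homomorphism
$$\bigoplus_{i\in I}C_0(\Gamma,C_i)\to B_j\otimes\mathcal K\otimes\mathcal K(\ell^2(\Gamma\times I)),$$
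which induces $P_j\to Y^j$. Let $B_{j+1}$ be the suspension of its mapping cone. By Bott periodicity, $K(B_{j+1})\simeq Y^{j+1}$. The double suspension of the target is an ideal in $B_{j+1}$, and we use this inclusion to transport the $KK^\Gamma$-class.

We arrive at an algebra $B$ with $K_*(B)\cong\pi_*Y$ and a class in $KK^\Gamma(\mathbf C,B)$ lifting $e(1)$. Add a degenerate cycle to a cycle representing this class. We obtain a full equivariant Hilbert $B$-module $\mathcal E=\mathcal E'\otimes\ell^2$, with trivial action on $\ell^2$, and an invariant unitary $u\in\mathcal L(\mathcal E)/\mathcal K(\mathcal E)$. Replacing $u$ by $u^*$ if necessary, we may assume that its index is $-e(1)$.

Represent $\mathcal O_2$ unitally on the factor $\ell^2$, giving $\rho:\mathcal O_2\to\mathcal L(\mathcal E)$. Let $B'$ be the preimage of $u\rho(\mathcal O_2)u^*$ in $\mathcal L(\mathcal E)$. This is a $\Gamma$-invariant unital extension of $\mathcal O_2$ by $\mathcal K(\mathcal E)$. It is separable and nuclear, satisfies the UCT, and has $K_*(B')\cong\pi_*Y$ equivariantly.

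To compute the class of the unit, lift $\operatorname{diag}(u,u^*)$ to a unitary $w$. The index of $u$ is $[w\operatorname{diag}(1,0)w^*]-[1]$. The first projection is the image of $1$ under the $*$-homomorphism
$$\mathcal O_2\to M_2(B'),\qquad a\mapsto w\operatorname{diag}(\rho(a),0)w^*,$$
so its class in $K_0(B')$ is zero. Hence $[1]=e(1)$.

Finally, let $A$ be Kumjian's algebra for an infinite multiple of a faithful regular covariant representation of $B'$. The group $\Gamma$ acts on the correspondence, and hence on $A$, extending its action on $B'$. ∎

**Theorem 2.4.** *Let $A$ be a Kirchberg algebra, unital or not, with finitely generated K-theory. Then $\operatorname{Aut}(A)\to\operatorname{Aut}K_*(A)$ splits over a subgroup of finite index.*

*Proof.* Write $K_i(A)=\mathbf Z^{r_i}\oplus T_i$ with $T_i$ finite. Write $[1]=(v,t)$ if $A$ is unital, and put $(v,t)=0$ otherwise. Let $\Gamma_0$ and $\Gamma_1$ be the groups of Theorem 1.3 for $(r_0,v)$ and $(r_1,0)$, with realizations $Y_0$ and $Y_1$. If $r_i=0$, take $\Gamma_i$ trivial and $Y_i=0$.

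The subgroup $GL_{r_i}(\mathbf Z)$ has finite index in $\operatorname{Aut}(\mathbf Z^{r_i}\oplus T_i)$. So $\Gamma=\Gamma_0\times\Gamma_1$ has finite index in $\operatorname{Aut}K_*(A)$. It also has finite cohomological dimension.

Let $Y$ be the sum of $Y_0$, $\Sigma Y_1$, and a constant $KU$-module with homotopy groups $T_0$ and $T_1$. The element $(v,t)$ comes from a morphism $KU\to Y$. Apply Proposition 2.3, and stabilize if $A$ is not unital. The Kirchberg–Phillips theorem identifies the resulting algebra with $A$, compatibly with the identification of K-theory. ∎

**Corollary 2.5.** *Let $A$ be a Kirchberg algebra whose K-groups are direct sums of cyclic groups with torsion of bounded exponent. Then $\operatorname{Aut}(A)\to\operatorname{Aut}K_*(A)$ splits over a subgroup of finite index if and only if $K_*(A)$ is finitely generated.*

*Proof.* One direction is Theorem 2.4. If $K_*(A)$ is not finitely generated, it has the form $M^{(\infty)}\oplus M'$, with $M$ a nonzero cyclic group and with $[1]\in M'$ in the unital case. The group $SL_\infty(\mathbf Z)=\bigcup_n SL_n(\mathbf Z)$ acts on the first summand.

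This group has no nontrivial finite quotient. Indeed, in such a quotient two elementary matrices $E_{1j}$ and $E_{1k}$ have the same image. Taking commutators with $E_{jm}$, for a new index $m$, shows that $E_{1m}$ has trivial image, and its conjugates generate the group. So every subgroup of finite index in $\operatorname{Aut}K_*(A)$ contains the image of $SL_\infty(\mathbf Z)$, and Theorem 1.2 applies. ∎

**Theorem 2.6.** *Let $\Gamma$ be virtually polycyclic of Hirsch length at least four. There are a Kirchberg algebra $A$ with $K_*(A)=(\mathbf Z^r,0)$ and an action of $\Gamma$ on $K_*(A)$ that does not lift to $A$. The algebra may be taken stable, or unital with $[1]=0$. In particular, four commuting automorphisms of finite order of $K_*(A)$ need not lift to commuting automorphisms of $A$.*

*The same holds, with $K_0(A)$ free abelian of countable rank, for every countable group containing such a subgroup $\Gamma$.*

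*Proof.* Take $K_0(A)=L$, with $L$ as in Theorem 1.4. For the assertion about four automorphisms take $\Gamma=\mathbf Z^4$. For a larger group use the induced module, whose restriction to $\Gamma$ has $L$ as a direct summand. ∎

**Example 2.7.** The obstruction applies equally to stably finite algebras. Let $L$ be the lattice of Theorem 1.4 for $\mathbf Z^4$. Order $\mathbf Q\oplus L$ by declaring $(a,x)>0$ when $a>0$, and take $(1,0)$ as order unit. This is a simple dimension group, and so is the $K_0$-group of a simple unital AF algebra with a unique trace. The action of $\mathbf Z^4$ on $L$ preserves the order and the unit. By Theorem 1.4 it is not induced by any action on the algebra.

Our results do not decide the splitting problem for every individual algebra. Theorem 2.1 shows that $n(p)\geq p$, but we have not determined the least possible value of $n(p)$, nor the least index in Theorem 2.4.

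## References

1. S. Barlak and G. Szabó, Rokhlin actions of finite groups on UHF-absorbing C\*-algebras, *Trans. Amer. Math. Soc.* **369** (2017), 833–859.
2. D. J. Benson, A. Kumjian and N. C. Phillips, Symmetries of Kirchberg algebras, *Canad. Math. Bull.* **46** (2003), 509–528.
3. U. Bunke, A. Engel and M. Land, A stable ∞-category for equivariant KK-theory, arXiv:2102.13372.
4. G. Carlsson, A counterexample to a conjecture of Steenrod, *Invent. Math.* **64** (1981), 171–174.
5. J. R. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, Classifying \*-homomorphisms I: Unital simple nuclear C\*-algebras, arXiv:2307.06480.
6. J. Cuntz, A new look at KK-theory, *K-Theory* **1** (1987), 31–51.
7. M. Izumi and H. Matui, Poly-ℤ group actions on Kirchberg algebras II, arXiv:1906.03818.
8. T. Katsura, A construction of actions on Kirchberg algebras which induce given actions on their K-groups, *J. Reine Angew. Math.* **617** (2008), 27–65.
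9. A. Kumjian, On certain Cuntz–Pimsner algebras, *Pacific J. Math.* **217** (2004), 275–289.
10. A. Lindenstrauss and R. McCarthy, On the Taylor tower of relative K-theory, *Geom. Topol.* **16** (2012), 685–750.
11. J. Lurie, *Higher Algebra*, 2017.
12. J. Lurie, *Spectral Algebraic Geometry*, 2018.
13. R. Meyer, On the classification of group actions on C\*-algebras up to equivariant KK-equivalence, arXiv:1906.11163.
14. N. C. Phillips, A classification theorem for nuclear purely infinite simple C\*-algebras, *Doc. Math.* **5** (2000), 49–114.
15. J. Rognes, Trace maps from algebraic K-theory to the integers (after Marcel Bökstedt), *J. Pure Appl. Algebra* **125** (1998), 277–286.
16. M. Rørdam, Classification of nuclear, simple C\*-algebras, in *Encyclopaedia of Mathematical Sciences* **126**, Springer, 2002.
17. J. R. Smith, Equivariant Moore spaces, in *Algebraic and Geometric Topology*, Lecture Notes in Math. **1126**, Springer, 1985.
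18. J. Spielberg, Non-cyclotomic presentations of modules and prime-order automorphisms of Kirchberg algebras, arXiv:math/0504287.
19. R. W. Thomason and T. Trobaugh, Higher algebraic K-theory of schemes and of derived categories, in *The Grothendieck Festschrift III*, Birkhäuser, 1990, 247–435.
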